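\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\hh{\mathbf{H}^3}
\def\rr{\mathbf{R}}
\def\zz{\mathbf{Z}}
\def\sph{\widehat{\mathbf{C}}}
\def\psl{\mathrm{PSL}_2(\mathbf{C})}
\def\Isom{\mathrm{Isom}}
\def\Sg{\Sigma}
\def\wt{\widetilde}

\title[Ending laminations without a genus bound]{An ending lamination theorem for infinitely generated Kleinian groups without a genus bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
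We prove that a hyperbolic 3-manifold in which every ball lies in an incompressible submanifold of controlled size is determined by its fundamental group and its ending laminations. The group may be infinitely generated, and neither the number of ends nor their genus is restricted. We also show that the control on the size cannot be omitted.
\end{abstract}

\maketitle

By the Ending Lamination Theorem of Minsky \cite{mi3} and Brock, Canary and Minsky \cite{bcm}, a hyperbolic 3-manifold with finitely generated fundamental group is determined by its topology and end invariants. Infinitely generated groups appear as soon as one takes geometric limits. Soma \cite{so} found the topological types of the geometric limits of quasi-Fuchsian groups of a fixed genus, and asked whether these limits are also determined by their ending data. Ohshika and Soma \cite{os} proved that they are. Brock, Minsky, Namazi and Souto \cite{bmns} proved the uniqueness of the hyperbolic structure on infinite gluings of finitely many types of compact manifolds, when the gluing maps are sufficiently complicated and have bounded combinatorics. Existence results for manifolds of infinite type are due to Souto and Stover \cite{ss} and Cremaschi \cite{cr}.

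In all of these works, the ends are cut off by surfaces of bounded genus. The genus of an end of a general hyperbolic 3-manifold is infinite, and then no single curve complex describes the end. The aim of this paper is to answer Soma's question for a class of manifolds in which such ends are allowed. Our hypothesis concerns one ball at a time.

Let $M=\hh/G$ be a non-compact, complete, orientable hyperbolic 3-manifold. A \emph{piece} of $M$ is a compact connected 3-submanifold whose boundary components have positive genus and are $\pi_1$-injective in $M$. It has \emph{size at most $C$} if it is the image of a simplicial complex made of at most $C$ regular unit tetrahedra under a piecewise smooth homeomorphism which is $C$-bi-Lipschitz for the path metrics. We call $M$ (or $G$) \emph{uniformly incompressible} if its injectivity radius has a positive lower bound and, for each $R>0$, there is $C(R)$ such that every ball of radius $R$ in $M$ lies in a piece of size at most $C(R)$. The limit set of $G$ is then the whole sphere, so $M$ has no conformal boundary.

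A \emph{surface subgroup} of $G$ is a subgroup $S$ isomorphic to $\pi_1(\Sg)$ for a closed orientable surface $\Sg$ of genus at least two. It is \emph{degenerate} if it is not quasi-Fuchsian. By the Covering Theorem \cite{tl,ca}, degenerate surface subgroups come only from tame ends of $M$. A discrete faithful representation $\rho$ of $G$ \emph{preserves ending laminations} if, for each degenerate surface subgroup $S$, every ending lamination of $\hh/S$ is also an ending lamination of $\hh/\rho(S)$.

\begin{mtheorem}\label{main_a}
Let $M=\hh/G$ be uniformly incompressible. Then any discrete faithful representation $\rho:G\to\psl$ preserving ending laminations is conjugate in $\Isom(\hh)$ to the inclusion. Equivalently, any homotopy equivalence from $M$ to an orientable hyperbolic $3$-manifold which preserves ending laminations is homotopic to an isometry.
\end{mtheorem}

Thus the ends of $M$ which are not tame carry no invariants. Nothing else is assumed about $\hh/\rho(G)$. A priori it may have a different topological type, cusps, short geodesics or conformal boundary.

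\begin{mcorollary}\label{main_b}
Suppose that $M=\hh/G$ is uniformly incompressible and $G$ has no degenerate surface subgroups. Let $K_1\subset K_2\subset\cdots$ be an exhaustion of $M$ by pieces, and let $\rho_n:\pi_1(K_n)\to\psl$ be arbitrary discrete faithful representations. Then, after conjugation in $\Isom(\hh)$, $\rho_n(g)$ converges to $g$ for every $g\in G$.
\end{mcorollary}

\begin{example}
Add a handle to each face of the boundary of a cube. By Myers \cite{my}, the disjoint union of this surface and a closed surface of genus two is the incompressible boundary of a compact, irreducible, atoroidal and acylindrical manifold $V$. Regard the six faces and the extra surface as mirrors, with right angles along the edges. Since disks and incompressible annuli in $V$ are boundary parallel, this orbifold is hyperbolic by Thurston's Uniformization Theorem (see \cite{ka}). Reflect $V$ in its faces following the cubical tiling of $\rr^3$, and then glue the remaining boundary components in mirror pairs, chosen in any manner.

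A box of copies of $V$ is locally convex. Its group is freely indecomposable, being amalgamated from such groups over non-trivial subgroups. Every $R$-ball is covered by boundedly many boxes of bounded size which meet only along the closed surfaces. So the resulting manifold is uniformly incompressible. Since the pairing is arbitrary, it need not be periodic. The outer boundary of an $n\times n\times n$ box has genus $6n^2$.
\end{example}

The next theorem shows that some uniformity is needed once the genus is unbounded.

\begin{mtheorem}\label{main_c}
There exists a hyperbolic $3$-manifold $M=\hh/G$ with the following properties.
\begin{enumerate}[\rm (i)]
\item The injectivity radius of $M$ has a positive lower bound, and $M$ is exhausted by pieces with totally geodesic boundary.
\item The limit set of $G$ is $\sph$, and $G$ has no degenerate surface subgroups.
\item $G$ has an infinite dimensional family of mutually non-conjugate quasiconformal deformations.
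\end{enumerate}
\end{mtheorem}

\begin{remark}
When $G$ is finitely generated, Theorem \ref{main_a} is known and goes back to Minsky \cite{mi1,mi2}. As in \cite{mi3,bcm}, we first construct a Lipschitz map and then improve it. The use of Thurston's compactness theorems along an exhaustion is borrowed from \cite{ss,cr}. The last step of the proof is McMullen's rigidity argument \cite{mc}, as in \cite{bmns}. The deformations in Theorem \ref{main_c} are supported on the dissipative part of the limit set, a mechanism described by Sullivan \cite{su}. The main new step is Proposition \ref{key}, which takes the place of a genus bound.
\end{remark}

Theorem \ref{main_a} requires bounded geometry of $M$. In particular it does not contain the theorem of \cite{os}, where cusps are essential. We leave the following common generalization open.

\begin{problem}
Does Theorem \ref{main_a} hold for type-preserving representations when $M$ has thin parts and the size of a piece is replaced by its Heegaard genus?
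\end{problem}

Section \ref{S_1} collects the known results which we use. In Section \ref{S_2}, we show that cyclic splittings of large pieces cannot cut a fixed piece unless they cut a degenerate surface subgroup. Section \ref{S_3} deduces that $\rho$ admits an equivariant Lipschitz map. Section \ref{S_4} shows that this map is a quasi-isometry and proves Theorem \ref{main_a} and Corollary \ref{main_b}. Theorem \ref{main_c} is proved in Section \ref{S_5}.

\section{Preliminaries}\label{S_1}

All Kleinian groups are torsion-free. We fix a base point $o\in\hh$, and write $\Lambda(G)$ and $\Omega(G)$ for the limit set and the domain of discontinuity of $G$. If two elements of a Kleinian group do not commute, then neither do their non-trivial powers. An \emph{$L$-pair at $x\in\hh$} is a pair of non-commuting elements, each moving $x$ by at most $L$.

\begin{lemma}\label{pair}
For each $L$ there is $r=r(L)>0$ such that the following hold for any $L$-pair $a,b$ at $x$ in any Kleinian group.
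\begin{enumerate}[\rm (i)]
\item Every non-trivial element of the group moves $x$ by at least $1/r$.
\item If $a,b$ is also an $L$-pair at $y$, then $d(x,y)\leq r$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a non-trivial element moves $x$ sufficiently little, then the $L$-ball about $x$ lies in one component of the preimage of the Margulis thin part. Then $a$ and $b$ preserve this component and commute. This shows (i).

Suppose that (ii) fails for a sequence $a_n,b_n,x_n,y_n$, and move the midpoint of $[x_n,y_n]$ to $o$. By convexity, $a_n,b_n$ is an $L$-pair at every point of this segment. Subsequential limits of $a_n$ and $b_n$ move all points of a geodesic line by at most $L$. Hence they fix its end points and commute. So $[a_n,b_n]$ tends to the identity, contrary to (i).
\end{proof}

\subsection{Surface groups}
Let $S\cong\pi_1(\Sg)$ be a Kleinian group and $Q=\hh/S$. A \emph{curve} is an essential simple closed curve on $\Sg$, and its \emph{length} is the translation length of the corresponding element. Pleated surfaces are always homotopy equivalences $\Sg\to Q$. For (S1)--(S3), see \cite{tl,bo,ca} and \cite[Section 2]{mi3}.

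\begin{enumerate}[\rm (S1)]
\item $Q$ is homeomorphic to $\Sg\times\rr$. An end without cusps is either geometrically finite or \emph{degenerate}, that is, exited by pleated surfaces. The geodesics of a sequence of curves exit a degenerate end if and only if the curves converge to its ending lamination in the Gromov boundary of the curve complex. If both ends are degenerate, their ending laminations differ.
\item If the injectivity radius of $Q$ is at least $\varepsilon$, there is $d_0=d_0(\Sg,\varepsilon)$ as follows. Every pleated surface has diameter at most $d_0$, and at each of its points it carries loops of length at most $d_0$ generating $S$. Every point of the convex core is within $d_0$ of a pleated surface. The boundary components of the convex core are pleated surfaces, and the geodesics of two disjoint curves lie on a common pleated surface.
\item (Covering Theorem.) If $Q$ covers a hyperbolic 3-manifold of infinite volume, then the covering is finite-to-one on a neighborhood of each degenerate end.
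\end{enumerate}

We also need the a priori bounds in the form given by Bowditch \cite[Section 1]{bow2}. Any two curves are joined by a tight geodesic in the curve complex, and subpaths of tight geodesics are tight.

\begin{enumerate}[\rm (S4)]
\item[(S4)] Given $\Sg$, $L$ and $s$, there are $L'$ and $s'$ such that the following hold for every $Q$ and every tight geodesic $\gamma_0,\dots,\gamma_p$. If $\gamma_0$ and $\gamma_p$ have length at most $L$, then all $\gamma_i$ have length at most $L'$. If $\gamma_0$ and $\gamma_p$ are within distance $s$ of curves of length at most $L$, then $\gamma_i$ has length at most $L'$ for $s'\leq i\leq p-s'$.
\end{enumerate}

Cusps are allowed in (S4), since lengths are continuous and quasi-Fuchsian groups are dense \cite{bcm}.

\subsection{Characteristic submanifolds}
A \emph{cyclic $B$-tree} is a simplicial tree on which a group $B$ acts without inversions and with cyclic (possibly trivial) edge stabilizers. A subgroup is \emph{elliptic} if it fixes a vertex. If a surface subgroup is not elliptic, its action on its minimal subtree is dual to a family of disjoint curves \cite[Theorem III.2.6]{ms}.

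Let $K$ be a compact, orientable, irreducible 3-manifold with non-empty incompressible boundary. Suppose that $B=\pi_1(K)$ is isomorphic to a Kleinian group without parabolics, and is not virtually a closed surface group. The frontier annuli of the characteristic submanifold of $K$ define a cyclic $B$-tree. After merging adjacent vertices with cyclic stabilizers and subdividing edges where necessary, we get a tree $T_B$ with the following properties (see \cite{jo,bow1}).

\begin{enumerate}[\rm (J1)]
\item Every edge joins a vertex with cyclic stabilizer to a \emph{large} vertex, that is, one with non-abelian stabilizer. The stabilizers of distinct edges at a large vertex intersect trivially.
\item A large vertex is either a \emph{window} or \emph{rigid}. The stabilizer of a window is the free fundamental group of an $I$-bundle over a compact surface with boundary, and the incident edge groups are boundary subgroups of this surface. The stabilizer of a rigid vertex is the fundamental group of a component of the complement of the characteristic submanifold.
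\item (Johannson \cite[Theorem 24.2]{jo}.) A homotopy equivalence from $K$ to another such manifold is homotopic to a map which is an embedding on the complement of the characteristic submanifold.
\end{enumerate}

\subsection{Bounded sequences}\label{ss_bdd}
A sequence $\{\tau_n\}$ of discrete faithful representations of a group is \emph{bounded on} a subgroup $A$ if there are points $y_n\in\hh$ with $\sup_n d(y_n,\tau_n(a)y_n)<\infty$ for each $a\in A$. If $A$ is non-abelian, Lemma \ref{pair} shows that $\{y_n\}$ is unique up to bounded distance. We call its class the \emph{center} of $A$.

The group acts on such classes through the $\tau_n$, and $\{\tau_n\}$ is bounded on the stabilizer of any class. Two subgroups on which $\{\tau_n\}$ is bounded have the same center if their intersection is non-abelian. In particular, boundedness on a non-abelian $A$ implies boundedness on any group containing $A$ with finite index.

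\begin{theorem}[Thurston {\cite[Theorems 0.1, 1.3, 3.1]{tiii}}]\label{window}
Let $\{\tau_n\}$ be a sequence of discrete faithful representations of a group $B$.
\begin{enumerate}[\rm (i)]
\item If $B=\pi_1(K)$ is as above, then $\{\tau_n\}$ is bounded on the stabilizer of each rigid vertex of $T_B$, and each element of an edge stabilizer has bounded translation length.
\item If $B=\pi_1(\Sg)$ and two curves which fill $\Sg$ have bounded length, then $\{\tau_n\}$ is bounded on $B$.
\end{enumerate}
\end{theorem}

We use only the first assertion of \cite[Theorem 0.1]{tiii}. The counterexample of Ohshika \cite{oh} concerns the second one.

\section{Uniformly incompressible manifolds}\label{S_2}

A piece $K$ of $\hh/G$ is irreducible and $\pi_1$-injective. The stabilizer of a component $\wt K$ of its preimage in $\hh$ is called a \emph{piece group}, and the stabilizers of the components of $\partial\wt K$ are its \emph{boundary groups}.

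Suppose that $G$ is uniformly incompressible. Then $G$ has no parabolics, the boundary groups are surface subgroups, and every finitely generated subgroup lies in a piece group. Using the pieces of size at most $C(1)$, we find a constant $D$ such that $G$ has a $D$-pair at every point of $\hh$. Hence the injectivity radius is bounded above and $\Lambda(G)=\sph$.

\subsection{Geometric limits}

\begin{lemma}\label{limit}
Let $\{G_n\}$ be a sequence of conjugates of a uniformly incompressible group. After passing to a subsequence, it converges geometrically to a uniformly incompressible group $H$. Moreover, for each finitely generated $A\subset H$ and all large $n$, there is an injective homomorphism $\varphi_n:A\to G_n$ with $\varphi_n(a)\to a$ for all $a\in A$.
\end{lemma}

Since the $G_n$ are uniformly discrete, any sequence $g_n\in G_n$ converging to $a$ equals $\varphi_n(a)$ for large $n$. In particular, the maps $\varphi_n$ for different $A$ are eventually compatible.

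\begin{proof}
The lower bound on the injectivity radius gives a geometric limit $H$ with the same bound. The manifold $X=\hh/H$ is non-compact. Fix $x\in X$ and $R>0$. Take pieces $K_n$ of $\hh/G_n$ of size at most $C(R+1)$ containing the $(R+1)$-balls about points converging to $x$. Along a subsequence, they are parametrized by the same complex $K$.

The almost isometries given by geometric convergence turn the parametrizations into uniformly Lipschitz embeddings $\iota_n:K\to X$. By the Ascoli--Arzel\`a Theorem, we may assume that these converge uniformly, so they are eventually homotopic to one another. If a loop in $K$ is contractible in $X$ under these maps, then it is contractible in $\hh/G_n$ for large $n$, and hence in $K$. So, for large $n$, $\iota_n(K)$ is a piece of size at most $2C(R+1)$ containing the $R$-ball about $x$. The identification of $\iota_n(K)$ with $K_n$ defines an injective $\varphi_n$ on its piece group. A diagonal argument over $R$, with $x$ the base point, completes the proof.
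\end{proof}

\subsection{Actions on trees}

\begin{lemma}\label{boundary}
A piece group $B$ is elliptic in a cyclic $B$-tree $T$ if all of its boundary groups are.
\end{lemma}
\begin{proof}
Choose an equivariant map $u:\wt K\to T$ which sends each component of $\partial\wt K$ to a vertex and is transverse to the midpoints of the edges. If the finitely generated group $B$ is not elliptic, some $g\in B$ acts on $T$ as a translation. Let $e$ be an edge on its axis, with midpoint $m$ and stabilizer $J$. Then $W=u^{-1}(m)/J$ is a closed surface, since it is identified with a closed subsurface of the interior of $K$. We regard $W$ as a surface in $\hh/J$.

A $g$-invariant path $l$ in $\wt K$ in general position meets $u^{-1}(m)$ an odd number of times. No non-trivial power of $g$ lies in $J$, so $l$ projects to a proper line in $\hh/J$. This line meets $W$ an odd number of times. That is impossible, because $\hh/J$ is an open ball or solid torus and so $H_2(\hh/J;\zz/2)=0$.
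\end{proof}

\begin{prop}\label{key}
Let $H$ be uniformly incompressible and $A\subset H$ finitely generated. Then there are a piece group $B\supset A$ and degenerate surface subgroups $S_1,\dots,S_k$ $(k\geq0)$ of $B$ such that $A$ is elliptic in every cyclic $B$-tree in which $S_1,\dots,S_k$ are elliptic.
\end{prop}
\begin{proof}
Set $X=\hh/H$. We may assume that $A$ is a piece group. Let $Z\subset X$ be the union of the images of the convex cores of the quasi-Fuchsian boundary groups of $A$. This is a compact set.

For each point of $X$, choose a piece of size at most $C(D+2)$ containing the $(D+2)$-ball about it. For a lift $y\in\hh$ of the point, let $E_y$ be the stabilizer of the lift of this piece containing $y$. If $d(y,y')\leq1$, then $E_y\cap E_{y'}$ contains a $D$-pair at $y$, and so is non-abelian.

The boundary groups of the $E_y$ have genus at most some $h$. By (S2), a surface subgroup of genus at most $h$ whose convex core has image meeting $Z$ is conjugate to one generated by elements of a fixed finite set. So there are only finitely many conjugacy classes of such subgroups. The quasi-Fuchsian ones have compact convex cores. Up to conjugation in $E_y$, each boundary group of $E_y$ contains an $L$-pair at $y$, with $L$ independent of $y$. This is also an $L$-pair at the nearest point of the convex hull of that group. By Lemma \ref{pair}, $y$ is at bounded distance from the hull. Hence there is a compact set $Z'\subset X$ such that:
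\begin{equation}\label{far}
\parbox{0.85\textwidth}{if $y$ projects outside $Z'$, then the convex core of each quasi-Fuchsian boundary group of $E_y$ has image disjoint from $Z$.}
\end{equation}

Take a piece $K$ containing $Z'$ in its interior, with a lift $\wt K$ whose stabilizer $B_0$ contains $A$. Let $Y\subset\partial\wt K$ be the preimage of a finite subset of $\partial K$ which is $1/2$-dense in the path metric of each component. Since $Y/B_0$ is finite, some piece group $B$ contains $B_0$ and all $E_y$ with $y\in Y$. Let $S_1,\dots,S_k$ represent the $B$-conjugacy classes of the degenerate boundary groups of $A$ and of these $E_y$.

Suppose that $A$ is not elliptic in a cyclic $B$-tree in which the $S_i$ are elliptic. By Lemma \ref{boundary}, some quasi-Fuchsian boundary group $S$ of $A$ is not elliptic. Choose an edge $e$ of the minimal subtree of $S$, and let $T$ be the tree obtained by collapsing all edges outside the $B$-orbit of $e$. Then $S$ is not elliptic in $T$, while the $S_i$ are. The stabilizer of $e$ meets $S$ non-trivially. So the axis in $\hh$ of every edge stabilizer of $T$ projects into $Z$.

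Let $y\in Y$. A surface subgroup which is not elliptic in $T$ meets an edge stabilizer non-trivially, and so its convex hull contains one of these axes. By \eqref{far} and the choice of the $S_i$, all boundary groups of $E_y$ are elliptic in $T$. By Lemma \ref{boundary}, $E_y$ fixes a vertex $v(y)$.

A non-abelian group fixes at most one vertex of $T$. Hence $v(y)$ is unique, and $v(y)=v(y')$ whenever $d(y,y')\leq1$. Thus $v$ is $B_0$-equivariant and is constant on the points of $Y$ in each component of $\partial\wt K$. It follows that every boundary group of $B_0$ is elliptic in $T$. By Lemma \ref{boundary} once more, $B_0$ is elliptic in $T$. This contradicts $S\subset B_0$.
\end{proof}

\section{Length bounds}\label{S_3}

We begin with a relative form of Theorem \ref{window} adapted to Proposition \ref{key}.

\begin{lemma}\label{relative}
Let $A\subset B$ be piece groups, with $A$ not virtually a surface group, and let $S_1,\dots,S_k$ be surface subgroups of $B$. Suppose that $A$ is elliptic in every cyclic $B$-tree in which the $S_i$ are elliptic. If a sequence $\{\tau_n\}$ of discrete faithful representations of $B$ is bounded on each $S_i$, then it is bounded on $A$.
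\end{lemma}
\begin{proof}
The group $B$ is not virtually a surface group either, so $T_B$ is defined. Write $B_v$ for the stabilizer of a vertex $v$. For a conjugate $S$ of some $S_i$, let $T_S\subset T_B$ be its minimal subtree, or its fixed vertex if $S$ is elliptic.

Let $v$ be a large vertex of $T_S$. We claim that $\{\tau_n\}$ is bounded on $B_v$, with the same center as $S$. If $T_S=\{v\}$, then $B_v\supset S$ is not free, so $v$ is rigid and Theorem \ref{window} applies. Otherwise $S\cap B_v$ is the group of a complementary component of the dual curves. By (J1) this component is not an annulus, so $S\cap B_v$ is non-abelian. If $v$ is rigid, the claim follows again from Theorem \ref{window}. If $v$ is a window, the inclusion $S\cap B_v\subset B_v$ is induced by a $\pi_1$-injective boundary preserving map between compact surfaces of negative Euler characteristic. Such a map is homotopic to a finite covering. So $S\cap B_v$ has finite index in $B_v$, and the claim follows from Subsection \ref{ss_bdd}.

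Consider the equivalence relation on large vertices generated by lying in a common $T_S$. It is generated by pairs adjacent to a common cyclic vertex. Folding the corresponding pairs of edges gives a $B$-tree, whose vertices are the cyclic vertices of $T_B$ and the equivalence classes. This is a cyclic $B$-tree in which every $S_i$ is elliptic. So the non-abelian group $A$ preserves an equivalence class.

If this class meets no $T_S$, it is a single vertex. The vertex is rigid since $A$ is not free, and we are done by Theorem \ref{window}. Otherwise, by the claim, the groups $B_v$ for $v$ in the class have a common center. Since $A$ permutes these groups by conjugation, it fixes this center.
\end{proof}

From now until the end of the proof of Theorem \ref{main_a}, $G$ and $\rho$ are as in that theorem. We regard $\rho$ also as a representation of any given conjugate of $G$, through the conjugation. The next lemma is the only place where the hypothesis on ending laminations is used.

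\begin{lemma}\label{common}
For each $\Sg$ there is $L$ with the following property. For any subgroup $S\cong\pi_1(\Sg)$ of $G$ and any point $x$ of the convex hull of $S$, there is an element $a\in S$, represented by a curve, such that $d(x,ax)\leq L$ and $\rho(a)$ has translation length at most $L$.
\end{lemma}
\begin{proof}
Set $Q=\hh/S$. We say that a curve is \emph{$L$-short} if it has length at most $L$ for both $S$ and $\rho(S)$. All constants below are independent of $S$.

\emph{Step 1. There is $L_1$ such that each boundary component of the convex core of $Q$ is within $L_1$ of the geodesic of an $L_1$-short curve.}

Suppose that a subgroup $S^n$ violates this for $L_1=n$. Conjugate $G$ to $G_n$ so that $o$ lies over the boundary component in question. By (S2) and Lemma \ref{limit}, we may assume that $G_n$ converges to $H$ and that generating sets of $S^n$ converge to a generating set of a subgroup $S^\infty\subset H$. Then $\varphi_n:S^\infty\to S^n$ is an isomorphism for large $n$.

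Seen from $o$, each $\Lambda(S^n)$ lies in a closed hemisphere, and hence so does $\Lambda(S^\infty)$. Since $\Lambda(H)=\sph$, $S^\infty$ lies in a piece group $B$ with a larger limit set. This $B$ is not virtually a surface group. If $S^\infty$ fixes a vertex of $T_B$, that vertex is rigid, and we let $a\in S^\infty$ represent any curve. Otherwise, we let $a$ represent a curve and lie in an edge stabilizer. By Theorem \ref{window}\,(i) applied to $\rho\circ\varphi_n$, the translation length of $\rho(\varphi_n(a))$ is bounded. Since $\varphi_n(a)\to a$, this is a contradiction.

\emph{Step 2. There is $L_2$ such that each degenerate end of $Q$ is exited by the geodesics of $L_2$-short curves.}

The ending lamination $\lambda$ of the end is also an ending lamination of $\rho(S)$. Taking shortest curves on exiting pleated surfaces, we get curves $\alpha_j\to\lambda$ and $\beta_j\to\lambda$ whose lengths, for $S$ and for $\rho(S)$ respectively, are bounded in terms of $\Sg$. By (S4), the vertices of a tight geodesic $[\alpha_0,\alpha_j]$ have uniformly bounded length for $S$, and those of a tight geodesic $[\beta_0,\beta_j]$ have uniformly bounded length for $\rho(S)$.

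The curve complex is Gromov hyperbolic. So, for large $j$, $[\alpha_0,\alpha_j]$ has arbitrarily long subpaths, arbitrarily close to $\lambda$, which stay within a distance depending only on $\Sg$ of $[\beta_0,\beta_j]$. By the second assertion of (S4), their middle vertices are $L_2$-short for a uniform $L_2$. Their geodesics exit the end by (S1).

\emph{Step 3.} Take a pleated surface $P$ within $d_0$ of the image of $x$. For each end of $Q$, choose a curve as in Step 1 or Step 2, together with a proper ray from its geodesic out to that end. For a geometrically finite end, we take a ray which leaves the convex core for good after length at most $L_1$. For a degenerate end, we take the geodesic and the ray so far out that they miss $P$.

Join the two curves by a tight geodesic $\gamma_0,\dots,\gamma_p$. By (S4), all $\gamma_i$ are $L_3$-short for a uniform $L_3$. By (S2), the geodesics of $\gamma_i$ and $\gamma_{i+1}$ lie on a pleated surface of diameter at most $d_0$. These surfaces and the two rays contain a proper line joining the two ends of $Q$, and this line must meet $P$. So the geodesic of some $\gamma_i$ is at uniformly bounded distance from the image of $x$.
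\end{proof}

\begin{lemma}\label{degenerate}
Let $G_n$, $H$ and $\varphi_n$ be as in Lemma \ref{limit}, where the $G_n$ are conjugates of $G$. Then $\{\rho\circ\varphi_n\}$ has a subsequence which is bounded on a given degenerate surface subgroup $S$ of $H$.
\end{lemma}
\begin{proof}
Let $x$ lie on the axis of an element of $S$. Then $x$ is a limit of points of the convex hulls of $\varphi_n(S)$. By Lemma \ref{common}, there are $a_n\in S$ represented by curves such that $\varphi_n(a_n)$ moves $x$ by at most $L+1$ and $\rho(\varphi_n(a_n))$ has translation length at most $L$. Along a subsequence, $\varphi_n(a_n)$ converges to some $a\in H$, and so equals $\varphi_n(a)$. Since $\varphi_n$ is eventually injective on $\langle S,a\rangle$, we have $a_n=a$. Thus we get a fixed curve of bounded length for $\rho\circ\varphi_n$. Its geodesic in $\hh/S$ is within a distance independent of $x$ from the image of $x$.

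Since $S$ is degenerate, we can do this for two points whose images in $\hh/S$ are very far apart. The two curves fill $\Sg$, for otherwise their geodesics would be within $2d_0$ of each other by (S2). Now apply Theorem \ref{window}\,(ii).
\end{proof}

\begin{prop}\label{lipschitz}
There is a Lipschitz map $F:\hh\to\hh$ with $F\circ g=\rho(g)\circ F$ for all $g\in G$.
\end{prop}
\begin{proof}
We claim that there is $L$ such that, for every $x\in\hh$, some point $y(x)$ is moved at most $L$ by $\rho(g)$ for all $g\in G$ with $d(x,gx)\leq D+2$.

Suppose that this fails at $x_n$ for $L=n$. Conjugate $G$ to $G_n$ so that $x_n$ becomes $o$, and take $H$ and $\varphi_n$ as in Lemma \ref{limit}. Let $A\subset H$ be a piece group containing all elements which move $o$ by at most $D+2$. For large $n$, $\varphi_n(A)$ contains all such elements of $G_n$. So it suffices to show that a subsequence of $\{\rho\circ\varphi_n\}$ is bounded on $A$.

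If $H$ has a surface subgroup of finite index, that subgroup is degenerate, and Lemma \ref{degenerate} gives boundedness on $H$. Otherwise, we may enlarge $A$ so that it is not virtually a surface group, because an increasing chain of closed surface groups stabilizes by the Euler characteristic. Take $B$ and $S_1,\dots,S_k$ from Proposition \ref{key}. By Lemma \ref{degenerate}, a subsequence is bounded on each $S_i$. By Lemma \ref{relative}, it is bounded on $A$. This proves the claim.

Since $G$ acts freely, $y(x)$ can be chosen equivariantly. If $d(x,x')\leq1$, the image of a $D$-pair at $x$ is an $L$-pair at both $y(x)$ and $y(x')$. Hence $d(y(x),y(x'))\leq r(L)$. Restrict $y$ to a $G$-invariant, uniformly discrete net, and interpolate by barycenters using an invariant, uniformly Lipschitz partition of unity. This gives $F$.
\end{proof}

\section{Proof of Theorem \ref{main_a}}\label{S_4}

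\subsection{Surjectivity of equivariant maps}

\begin{lemma}\label{onto}
Let $H$ be uniformly incompressible and $\tau$ a discrete faithful representation of $H$. Then any proper, Lipschitz, $\tau$-equivariant map $\Phi:\hh\to\hh$ is surjective.
\end{lemma}
\begin{proof}
For a surface subgroup $S$ of $H$, $\Phi$ induces a proper map $f$ from $Q=\hh/S$ to $Q'=\hh/\tau(S)$, which is a homotopy equivalence. Both manifolds are homeomorphic to $\Sg\times\rr$. If $f$ sends the two ends of $Q$ to different ends of $Q'$, then it has degree $\pm1$, and so $f$ and $\Phi$ are surjective. We will find such an $S$.

{\bf Case 1.} $H$ has a degenerate surface subgroup $S$.

Take pleated surfaces exiting a degenerate end of $Q$. Their images under $f$ exit an end of $Q'$, have bounded diameter, and carry non-commuting loops of bounded length. By Lemma \ref{pair}, they stay in a fixed thick part and within bounded distance of the convex core. So this end of $Q'$ has no cusps and is degenerate. It has the same ending lamination, namely the limit of the shortest curves on these surfaces. If both ends of $Q$ are degenerate, they therefore go to different ends by (S1).

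Otherwise $\Omega(S)\neq\emptyset$. Choose $g\in H$ with attracting fixed point in $\Omega(S)$. The images of $g^jo$ $(j>0)$ exit the geometrically finite end of $Q$. Under $f$, they go to infinitely many points of one fiber of $Q'\to\hh/\tau(H)$. The latter manifold has infinite volume, because $H$ contains no $\zz\times\zz$ and $H_3(H;\zz)=0$. By (S3), these points do not exit a degenerate end of $Q'$. So the two ends of $Q$ again go to different ends.

{\bf Case 2.} All surface subgroups of $H$ are quasi-Fuchsian.

Let $S$ be one of them. Since $\Lambda(H)=\sph$, some $g\in H$ has one fixed point in each component of $\Omega(S)$. By Proposition \ref{key}, $\langle S,g\rangle$ lies in a piece group $B=\pi_1(K)$ and is elliptic in every cyclic $B$-tree. The group $B$ is not virtually a surface group, as $\Lambda(B)\neq\Lambda(S)$. So $\langle S,g\rangle$ fixes a rigid vertex of $T_B$. That is, it preserves a lift $\wt P\subset\hh$ of a component of the complement of the characteristic submanifold of $K$. Applying (J3) to a homotopy equivalence from $K$ to a compact core of $\hh/\tau(B)$, we get an embedding $\psi:\wt P\to\hh$ which is $\tau$-equivariant for $\langle S,g\rangle$. Thus $\wt P/S$ is embedded in both $Q$ and $Q'$.

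Take a map from $\Sg$ to the interior of $\wt P/S$ inducing an isomorphism on $\pi_1$, and a $g$-invariant path $l$ in the interior of $\wt P$, in general position. The image of $l$ joins the two ends of $Q$, so it meets $\Sg$ an odd number of times. The same is then true in $Q'$. By $g$-equivariance, $\psi(l)$ and $\Phi(l)$ are at bounded distance. Hence the image of $\Phi(l)$ joins the two ends of $Q'$.
\end{proof}

\subsection{From Lipschitz maps to isometries}

\begin{prop}\label{qi}
The map $F$ of Proposition \ref{lipschitz} is a quasi-isometry.
\end{prop}
\begin{proof}
There is $L$ such that $\rho$ sends any $D$-pair at $x$ to an $L$-pair at $F(x)$. By Lemma \ref{pair}\,(i), the number of elements of $\rho(G)$ moving $F(x)$ by at most $2t+L$ is bounded in terms of $t$ alone. If $d(F(x),F(x'))\leq t$, a $D$-pair at $x'$ is mapped into this finite set. Since $\rho$ is faithful, Lemma \ref{pair}\,(ii) gives the following, with $r_0=r(D)$.
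\begin{equation}\label{mult}
\parbox{0.85\textwidth}{For each $t$ there is $m(t)$ such that, for all $x$, the preimage of the $t$-ball about $F(x)$ is covered by $m(t)$ sets of diameter at most $r_0$.}
\end{equation}
In particular $F$ is proper, and so it is surjective by Lemma \ref{onto}. It remains to show that $d(x,x')$ is bounded when $d(F(x),F(x'))\leq1$. The linear lower bound on distances then follows by subdividing geodesics in the target.

Suppose that $d(F(x_n),F(x_n'))\leq1$ and $d(x_n,x_n')\to\infty$. Compose $F$ with isometries on both sides so that $x_n$ and $F(x_n)$ become $o$. Denote the resulting map, group and representation by $F_n$, $G_n$ and $\rho_n$. After passing to a subsequence, $G_n$ converges to $H$ as in Lemma \ref{limit}, and $F_n$ converges locally uniformly to a Lipschitz map $\Phi$. By Lemma \ref{pair}\,(i), the groups $\rho_n(G_n)$ are uniformly discrete, so we may assume that they converge geometrically to a Kleinian group $H'$. We may also assume that $\tau(a)=\lim\rho_n(\varphi_n(a))$ exists for each $a\in H$. Uniform discreteness shows that $\tau:H\to H'$ is injective. The map $\Phi$ is $\tau$-equivariant. It is proper by \eqref{mult}, and hence surjective by Lemma \ref{onto}.

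We claim that $\tau(H)$ has finite index in $H'$. Let $z_1,\dots,z_k$ be points with $\Phi(z_i)=h_io$, $h_i\in H'$, and $k>m(1)$. Write $h_i=\lim\rho_n(g_{i,n})$. Then $F_n(g_{i,n}^{-1}z_i)\to o$. By \eqref{mult}, two of the $z_i$ have images within $r_0$ of each other in $\hh/G_n$ for infinitely many $n$, and hence in $\hh/H$. It follows that $\Phi^{-1}(H'o)$ has bounded image in $\hh/H$. Since $\Phi$ is surjective, $H'o$ has bounded image in $\hh/\tau(H)$. This proves the claim.

Let $a_n,b_n\in G_n$ be a $D$-pair at $x_n'$. We may assume that $\rho_n(a_n)$ and $\rho_n(b_n)$ converge to elements of $H'$. By the claim, there are $j>0$ and $a,b\in H$ with $\rho_n(a_n^j)\to\tau(a)$ and $\rho_n(b_n^j)\to\tau(b)$. By uniform discreteness and the faithfulness of $\rho_n$, we have $a_n^j=\varphi_n(a)$ and $b_n^j=\varphi_n(b)$ for large $n$. So the non-commuting elements $a_n^j,b_n^j$ move both $o$ and $x_n'$ by bounded amounts. This contradicts Lemma \ref{pair}\,(ii).
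\end{proof}

\begin{proof}[Proof of Theorem \ref{main_a}]
By Proposition \ref{qi}, $F$ extends to an equivariant quasiconformal homeomorphism of $\sph$. After conjugating $\rho$ by a reflection if necessary, it preserves orientation. Its Beltrami coefficient $\mu$ is $G$-invariant, and we must show that $\mu=0$. We recall the argument of McMullen \cite[Section 2]{mc}.

If $\mu\neq0$, choose a coordinate in which $0$ is a point of approximate continuity of $\mu$ with $\mu(0)\neq0$. The coefficients $\mu(z/n)$ are invariant under conjugates $G_n$ of $G$, and converge in measure to the constant $\mu(0)$. So a geometric limit $H$ of $\{G_n\}$ preserves a non-zero constant Beltrami coefficient on $\mathbf{C}$. Every element of $H$ then has real derivative, and hence fixes $\infty$. This is impossible, since $H$ is non-elementary by Lemma \ref{limit}. Therefore the extension of $F$ is a M\"obius transformation conjugating the inclusion to $\rho$.
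\end{proof}

\begin{proof}[Proof of Corollary \ref{main_b}]
Since $\Lambda(G)=\sph$ and $G$ has no degenerate surface subgroups, large piece groups are not virtually surface groups. By Proposition \ref{key} and Lemma \ref{relative} with $k=0$, $\{\rho_n\}$ is bounded on each of them. They all have the same center. Conjugate so that this center is the constant sequence $o$. Then any subsequence has a further subsequence converging pointwise to a representation $\rho$ of $G$. By Lemma \ref{pair}\,(i), $\rho$ is discrete and faithful. It preserves ending laminations vacuously, so it is conjugate to the inclusion by Theorem \ref{main_a}. As this applies to every subsequence, suitable conjugates of the whole sequence converge to the inclusion.
\end{proof}

\section{Proof of Theorem \ref{main_c}}\label{S_5}

Let $V$ be a compact hyperbolic 3-manifold with non-empty totally geodesic boundary, and let $\hh/\Gamma$ be its double. The lifts of the two halves divide $\hh$ into convex \emph{tiles}, bounded by planes. The limit set of each tile has area zero by Ahlfors' theorem (see \cite[Chapter 8]{tl}).

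Let $\Sg$ be a connected finite cover of a component of $\partial V$, and let $t>0$. The subgroup $\pi_1(\Sg)$ is separable in $\pi_1(V)$ by Agol \cite{ag}. So there is a finite cover $V(\Sg,t)$ of $V$, having $\Sg$ as a boundary component, into which the $t$-neighborhood of $\Sg$ in the cover associated to $\pi_1(\Sg)$ embeds. The same holds for the other half of the double.

Set $K_1=V$. Given $K_n$, we obtain $K_{n+1}$ by attaching to each boundary component $\Sg$ such a cover $V(\Sg,t_n)$ of the adjacent half, where $t_n$ is chosen below. The groups $B_n=\pi_1(K_n)$ form an increasing sequence of convex cocompact subgroups of $\Gamma$. The convex hull $\wt K_n$ of $B_n$ is a union of tiles. We take $o$ in the interior of $\wt K_1$.

For $\xi\in\sph$, let $U_\xi$ be the closed horoball centered at $\xi$ with $o\in\partial U_\xi$. We construct decreasing compact sets $E_n\subset\Omega(B_n)$, of area greater than a fixed $c>0$, such that
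\begin{equation}\label{horo}
U_\xi\cap B_no=\{o\}\quad\text{for all }\xi\in E_n.
\end{equation}
For $E_1$, take a disk in the interior of the boundary at infinity of the Dirichlet domain of $B_1$ centered at $o$.

Suppose that $E_n$ has been constructed. Consider the tiles adjacent to $\wt K_n$, and their boundary planes $P$ not contained in $\wt K_n$. Each $P$ bounds an open disk in $\sph$ on the side away from $o$. These disks cover $E_n$ up to a set of area zero. Choose a compact set $E_{n+1}\subset E_n$ of area greater than $c$ which is covered by finitely many of them, bounded by $P_1,\dots,P_k$. There is $R$ such that, whenever $\xi\in E_{n+1}$ lies in the disk of $P_i$, the part of $U_\xi$ on the same side of $P_i$ as $o$ is within $R$ of $o$.

Take $t_n$ greater than $R$ and than all $d(o,P_i)$. Then each $P_i$ is a boundary plane of $\wt K_{n+1}$. So $E_{n+1}\subset\Omega(B_{n+1})$, and $B_{n+1}o$ lies on the same side of $P_i$ as $o$. Moreover, every loop in the $t_n$-neighborhood of $K_n$ in $K_{n+1}$ is homotopic into $K_n$. Hence every element of $B_{n+1}\setminus B_n$ moves $o$ by more than $R$. This gives \eqref{horo} for $n+1$.

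\begin{proof}[Proof of Theorem \ref{main_c}]
Set $M=\bigcup K_n$ and $G=\bigcup B_n$. Then $M=\hh/G$ covers the closed manifold $\hh/\Gamma$, and (i) follows.

The stabilizer of any tile in $G$ has finite index in its stabilizer in $\Gamma$. So $\Lambda(G)$ contains the limit sets of all tiles, whose union is $\Gamma$-invariant and hence dense. A finitely generated subgroup of $G$ lies in some $B_n$, which is convex cocompact of infinite covolume. By the Covering Theorem \cite{ca}, the subgroup is convex cocompact as well. This proves (ii).

The set $E=\bigcap E_n$ has area at least $c$. Suppose that $\xi$ and $g\xi$ both lie in $E$ for some non-trivial $g\in G$. By \eqref{horo}, $g^{-1}o\notin U_\xi$ and $o\notin g^{-1}U_{g\xi}$. But these two horoballs have the same center, so one contains the other, a contradiction. Thus the $G$-translates of $E$ are disjoint.

Consequently, every measurable function on $E$ of sup-norm less than one extends to a $G$-invariant Beltrami coefficient, and defines a quasiconformal deformation of $G$. Since $\Lambda(G)=\sph$, conjugate deformations have the same Beltrami coefficient. This proves (iii).
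\end{proof}

\end{document}
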